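\documentclass{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\titledbox}[2]{\begin{center}\fbox{\parbox{0.93\textwidth}{\textbf{#1.} #2}}\end{center}}

\title{Minimizing Arbitrary Convex Finite Sums\\ in $\sqrt d$ Passes per Digit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to logarithmic factors, the cost of minimizing an average of $n$ arbitrary convex functions on $\R^d$ to high accuracy, when each query concerns one summand and $n$ is at least a fixed power of $d$. No smoothness, strong convexity or growth condition is assumed. Cutting-plane methods make about $d$ passes over the summands for each digit of accuracy. We give a randomized method that makes about $\sqrt d$: it reaches accuracy $\varepsilon$ with $\tilde O((n\sqrt d+\mathrm{poly}(d))\log(1/\varepsilon))$ queries. We also prove that $\tilde\Omega(n\sqrt d\log(1/\varepsilon))$ queries are necessary, even with derivatives of every order. The method learns a kinetic energy from a subsample and uses its conjugate to confine a Gibbs measure. This confinement lets logarithmically many passes identify all summands that are unsafe to subsample. For summands with power growth, logarithmically many passes per digit suffice.
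\end{abstract}

\section{Introduction}

We study the minimization of a finite sum of convex functions $f_i:\R^d\to\R$ over the Euclidean unit ball $\B$,
\begin{equation}\label{eq:problem}
\min_{x\in\B} f(x),\qquad f(x)=\frac1n\sum_{i=1}^n f_i(x).
\end{equation}
A \emph{query} is a pair $(i,x)$, and it returns $f_i(x)$ and a subgradient of $f_i$ at $x$. A \emph{pass} is $n$ queries, the price of one full gradient. We are interested in methods whose cost is essentially proportional to $\log(1/\varepsilon)$, where $\varepsilon$ is the error in function value.

Maddison, Paulin, Teh, O'Donoghue and Doucet \cite{hd} showed that linear convergence of momentum methods is not tied to smoothness and strong convexity. Their Hamiltonian descent methods use a second function, the kinetic energy $k$, which carries global information about the conjugate of $f$. They left open what can be achieved with stochastic gradients, and whether the information in $k$ can be estimated during the run. Together these lead to a basic question. If nothing is known about the summands except convexity, how many passes does a digit of accuracy cost?

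For smooth and strongly convex sums, sampling is known to improve on full gradients, and the optimal rates are governed by a condition number \cite{svrg,katyusha,ws}. Without such assumptions, the best bound we know of comes from cutting-plane methods, which use $O(nd\log(1/\varepsilon))$ queries \cite{ny}. Among methods that see only the values and subgradients of $f$ itself, this is optimal \cite{ny}. It is not clear that sampling can help, because a single summand may determine the minimizer.

We show that sampling saves a factor of $\sqrt d$, and no more. Theorem \ref{thm:upper} gives a method that succeeds with probability $0.9$ after
\begin{equation}\label{eq:upper}
O\Big(\big(n\sqrt d\,\log^4(nd)+d^{\,C}\big)\log\tfrac1\varepsilon\,\log\log\tfrac1\varepsilon\Big)
\end{equation}
queries, where $C$ is an absolute constant. Theorem \ref{thm:lower} shows that, for $\log(nd)\le cd$ and $\varepsilon\le(nd)^{-C}$, every randomized method needs
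\begin{equation}\label{eq:lower}
\Omega\Big(n\sqrt d\,\log^{-3/2}(nd)\,\log\tfrac1\varepsilon\Big)
\end{equation}
queries. For $n\ge d^{\,C}$ the bounds agree up to powers of $\log(nd)$ and one iterated logarithm. Thus $\sqrt d$ iterations per digit, the rate of the best interior-point methods for tall linear programs, is the black-box rate for arbitrary convex sums.

The upper bound rests on the following idea. A Gibbs measure can be moved to the minimizer in about $\sqrt d$ small steps, but each step needs polynomially many evaluations of $f$. We can afford these if we subsample the summands that are nearly affine where the measure lives, and evaluate the others exactly. The difficulty is to tell them apart. A summand may matter on an event of probability $1/\mathrm{poly}(d)$, and we can test it at only logarithmically many points per step.

We resolve this with a kinetic energy $k$, the logarithmic Laplace transform of a sublevel set of a subsample. Each position $x$ has a momentum $p$ with $x=\nabla k(p)$, and $p$ defines a distribution of test points around $x$. We add a multiple of $k^*$ to the Gibbs potential. A summand that passes the test with probability $0.95$ is then nearly affine with overwhelming probability under the Gibbs measure (Proposition \ref{prop:amplify}). Moreover, each test point is failed by only about $\sqrt n$ summands, up to a polynomial in $d$. The method shares with \cite{hd} the use of a conjugate pair to encode global geometry, but it is not a discretization of their differential equation.

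The remainder of this section collects notation, known results and related work. Section \ref{sec:gibbs} constructs the kinetic energy and studies the exact Gibbs measures. Section \ref{sec:alg} turns them into algorithms and treats summands with power growth. Section \ref{sec:lower} gives the lower bound. Proofs not given in the text are in the Appendix.

\subsection{Notation and Review of Log-Concave Measures}

Throughout, $n,d\ge2$, $|\cdot|$ is the Euclidean norm, and $t_+=\max\{t,0\}$. The letters $C,c$ and the symbol $O(\cdot)$ refer to positive absolute constants. The conjugate of $k$ is $k^*(x)=\sup_p\{\ip px-k(p)\}$. Distances between distributions are in total variation.

Let $\pi\propto e^{-U}$ be a density on a convex body, with $U$ convex and continuous. The next facts are standard. We include short proofs in Appendix \ref{app:gibbs}.

\begin{lem}[Level sets and covariance]\label{lem:lc}
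Let $\pi$ have mean $m$ and covariance $\Sigma$.
\begin{enumerate}
\item $\E_\pi U\le\min U+d$.
\item Every closed convex set of measure at least $0.9$ contains $m+\frac14\Sigma^{1/2}\B$.
\item If $U(v)\le\min U+t$, then $|\Sigma^{-1/2}(v-m)|\le4(d+t)$.
\end{enumerate}
\end{lem}

For a convex body $K$, define
\begin{equation}\label{eq:kinetic}
k(p)=\log\frac1{\vol K}\int_Ke^{\ip py}\,dy,\qquad
\nu_p(y)=\frac{e^{\ip py-k(p)}}{\vol K}\quad(y\in K).
\end{equation}
The distribution $\nu_p$ has mean $\nabla k(p)$ and covariance $\nabla^2k(p)$. The map $\nabla k$ is a bijection from $\R^d$ onto the interior of $K$, with inverse $\nabla k^*$. Write $|u|_x^2=\ip u{\nabla^2k^*(x)u}$. For $p=\nabla k^*(x)$, this is the norm defined by the inverse covariance of $\nu_p$. We use four published results.

\begin{itemize}
\item[(F1)] \emph{The Brascamp--Lieb inequality} \cite{bl}. Suppose that, on a neighbourhood of the support of $\pi$, $\Phi$ is $C^2$ with positive definite Hessian and $U-\Phi$ is convex. Then $\Var_\pi(u)\le\E_\pi\ip{\nabla u}{(\nabla^2\Phi)^{-1}\nabla u}$ for Lipschitz $u$. The case of non-smooth $U-\Phi$ follows by mollification.
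\item[(F2)] \emph{Self-concordance} \cite{be,chewi}. The function $k^*$ is self-concordant. Hence, if $s=|x'-x|_x<1$, then $(1-s)|u|_x\le|u|_{x'}\le|u|_x/(1-s)$ for all $u$ \cite[Theorem 4.1.6]{nesterov}.
\item[(F3)] \emph{Sampling and integration} \cite{lv06}. Suppose $H^{-1}\B\subseteq K\subseteq H\B$, $|p|\le H$ and $\delta\in(0,\frac12)$. Then $(dH/\delta)^{O(1)}$ membership tests for $K$ suffice to draw a point of $K$ whose law is within $\delta$ of $\nu_p$. They also suffice to compute $k(p)$ to within $\delta$ with probability $1-\delta$.
\item[(F4)] \emph{The ball walk} \cite{lv07}. With probability $\frac12$ this walk stays at $x$. Otherwise it proposes a uniform point $x'\in x+r\B$ and accepts it with probability $\min\{1,\pi(x')/\pi(x)\}$. Suppose the covariance of $\pi$ has eigenvalues in $[H^{-1},H]$ and the initial density $\mu$ satisfies $\int\mu^2/\pi\le e$. If $r\le(\delta/dH)^C$, then the walk is within $\delta$ of $\pi$ after $(dH/r\delta)^C$ steps. The usual hypothesis, a bound on $\mu/\pi$, is met after discarding the set where $\mu/\pi>10/\delta$.
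\end{itemize}

\subsection{Related Literature}

Cutting-plane methods \cite{ny,vaidya,jlsw} converge linearly on all convex functions. Dong et al.\ \cite{dong} reduced their cost on sums to $\tilde O(\sum_id_i\log(1/\varepsilon))$ queries when $f_i$ depends on $d_i$ coordinates. For general summands this is again $\tilde O(nd\log(1/\varepsilon))$. Variance reduction \cite{svrg,katyusha} gives linear rates that depend on a condition number. Dual preconditioning \cite{hd,dual} requires a kinetic energy matched to $f$ in advance.

For convex programs with $n$ constraints, Clarkson's algorithm \cite{clarkson} uses $O(dn)$ violation tests, apart from terms of lower order in $n$. Our subsample of size $\sqrt n$ follows his observation that a solution of a sampled problem violates few constraints. For explicit linear programs, Lee and Sidford \cite{ls} obtained $\tilde O(\sqrt d\log(1/\varepsilon))$ iterations. Jambulapati, Lee, Liu and Sidford \cite{norms,glm} sparsified sums of norms and generalized linear models. Section \ref{sec:power} is close to their work. Control variates for subsampled Metropolis chains are discussed in \cite{bdh}.

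Annealing in about $\sqrt d$ phases is due to Kalai and Vempala \cite{kv}, and we use the Gaussian cooling of Cousins and Vempala \cite{cv}. The function $k^*$ is the entropic barrier of Bubeck and Eldan \cite{be}. Isoperimetry for measures that are convex relative to a self-concordant function appears in \cite{llt}. The passage from a Poincar\'e inequality to concentration is due to Gromov and Milman \cite{gm}. To our knowledge, the use of these tools to screen summands is new.

Our lower bound combines a chain distributed over the summands, as in Woodworth and Srebro \cite{ws}, with a variant of the wall function of Bubeck et al.\ \cite{wall}. A recursive tiling supplies the factor $\log(1/\varepsilon)$.

\section{Gibbs Measures with a Learned Kinetic Energy}\label{sec:gibbs}

The method works in stages, each of which divides the error by four. This section describes one stage in normalized coordinates. Let
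\[
R=\lceil C_0\,d\log(nd)\rceil^{12},
\]
where $C_0$ is a large absolute constant that is fixed last. No exponent in an expression $R^{O(1)}$ depends on $C_0$.

\titledbox{Assumptions A}{
\begin{itemize}
\item[A.1] $h=\sum_{i=1}^nh_i$, each $h_i:\R^d\to\R$ is convex, and $h(0)=0$.
\item[A.2] $h$ has a minimizer $x_\star$, and the sets $S(t)=\{x:h(x)\le h(x_\star)+t\}$ satisfy $\B\subseteq S(1)\subseteq R\B$.
\end{itemize}}

\subsection{Learning the Kinetic Energy}

One pass at the origin gives subgradients $g_i\in\partial h_i(0)$. Put $g=\sum_ig_i$ and
\[
b_i(x)=h_i(x)-h_i(0)-\ip{g_i}x\ge0,\qquad\text{so that}\qquad h(x)=\ip gx+\sum_ib_i(x).
\]
Assumptions A give $h\ge-1$ everywhere and $h\le1$ on $S(1)$. Therefore $|g|\le1$, and $\sum_ib_i\le2R$ on $S(1)$.

Let $q=n^{-1/2}$ and $M=2000dR$. Form a set $\mathcal I$ by including each index independently with probability $q$, and define
\begin{equation}\label{eq:bodies}
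K_0=\Big\{y\in R\B:\ q^{-1}\sum_{i\in\mathcal I}b_i(y)\le M\Big\},\qquad K=0.99K_0,\qquad K'=0.99K.
\end{equation}
A membership test for any of these sets costs $|\mathcal I|$ queries. For the analysis, fix the vertices $w_0,\dots,w_d$ of a simplex of largest volume in $S(1)$.

\begin{lem}[Properties of the subsample]\label{lem:sub}
With probability at least $0.99$, the following hold.
\begin{enumerate}
\item $|\mathcal I|\le200\sqrt n$.
\item $K_0$ contains $d^{-1/2}\B$ and the points $x_\star,w_0,\dots,w_d$.
\item Every $y\in K$ satisfies $\sum_{i=1}^n\min\{b_i(y),q\}\le M':=2M(d+1)$.
\end{enumerate}
\end{lem}

In particular, at each point of $K$ at most $M'\sqrt n$ of the $b_i$ exceed $q$. For the rest of this section we fix a subsample with these properties. Our kinetic energy is the function \eqref{eq:kinetic} for the body $K$.

\begin{lem}[Properties of the kinetic energy]\label{lem:kin}
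Let $I_0=d\log(400R\sqrt d)$ and $x\in K'$. Then $0\le k^*(x)\le I_0$, and $|u|_x\le R^{O(1)}|u|$ for all $u$. With $\sqrt n\,(R/\xi)^{O(1)}$ queries one can compute $k^*(x)$ to within $\xi$ with probability $1-\xi$, and draw a point of $K$ whose law is within $\xi$ of $\nu_{\nabla k^*(x)}$.
\end{lem}

\subsection{Detecting Rare Events}

Given a density $\pi$ on $K'$, a \emph{test point} for $\pi$ is obtained by drawing $x\sim\pi$, setting $p=\nabla k^*(x)$, and drawing $y\sim\nu_p$. Test points always lie in $K$. The next result is the main step of the upper bound.

\begin{prop}[Amplification]\label{prop:amplify}
Let $\lambda$ be a positive integer and $L=(24\lambda)^2$. Let $\pi\propto\exp(-V_0-Lk^*)$ on $K'$, where $V_0:\R^d\to\R$ is convex. Suppose that a closed convex set $D$ contains a test point for $\pi$ with probability at least $0.95$. Then
\[
\pi\big\{x:\ x+u\in D\text{ whenever }|u|_x<\tfrac18\big\}\ge1-e^{-\lambda}.
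\]
\end{prop}

\begin{proof}
Define $\varphi(x)=\min\{\frac14,\inf_{w\notin D}|w-x|_x\}$. By Markov's inequality, the points $x$ with $\nu_{\nabla k^*(x)}(D)\ge0.9$ have $\pi$-measure at least $\frac12$. At such a point, Lemma \ref{lem:lc}(2) applied to $\nu_{\nabla k^*(x)}$ gives $\varphi(x)=\frac14$.

If $s=|x'-x|_x<1$, then (F2) and the triangle inequality give
\[
(1-s)(\varphi(x)-s)\le\varphi(x')\le\frac{\varphi(x)+s}{1-s}.
\]
So $\varphi$ is Lipschitz on $K'$, and $\ip{\nabla\varphi}{(\nabla^2k^*)^{-1}\nabla\varphi}\le(1+\varphi)^2\le\frac{25}{16}$ almost everywhere.

Put $a(t)=\pi\{\varphi<t\}$ and $\omega=1/(8\lambda)$. For $t\le\frac14$, consider $u=\min\{1,(t-\varphi)_+/\omega\}$. This function vanishes on a set of measure at least $\frac12$, so $\Var_\pi(u)\ge\frac12\E_\pi u^2\ge\frac12a(t-\omega)$. Its gradient is zero almost everywhere on $\{\varphi\ge t\}$. Applying (F1) with $\Phi=Lk^*$, we get
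\[
a(t-\omega)\le\frac{25}{8L\omega^2}\,a(t)=\frac{25}{72}\,a(t)\le e^{-1}a(t).
\]
Iterating $\lambda$ times from $t=\frac14$ gives $a(\frac18)\le e^{-\lambda}$.
\end{proof}

We will apply this to the sets $D=\{b_i\le q\}$, with $\lambda=O(\log(nR))$.

\subsection{Cooling to a Smaller Sublevel Set}

Assume $L=(24\lambda)^2\le R$, and put $\beta=20LI_0$. For $\alpha_0\ge1$ define
\begin{equation}\label{eq:gibbs}
\alpha_t=\Big(1-\frac1{4\sqrt\beta}\Big)^t\alpha_0,\qquad
U_t(x)=\beta h(x)+Lk^*(x)+\frac{\alpha_t}2|x|^2,\qquad \pi_t\propto e^{-U_t}\ \text{ on }K'.
\end{equation}
We stop at $\tau=\lceil4\sqrt\beta\log(\alpha_0R^2)\rceil$, so that $\alpha_\tau\le R^{-2}$. Since $\beta$ is $d$ times a logarithmic factor, $\tau$ is of order $\sqrt d$ up to logarithms.

\begin{lem}[The cooling path]\label{lem:path}
There is $\alpha_0=R^{O(1)}$ such that $\pi_0$ is within $1/(100R)$ of $\mathcal N(0,\alpha_0^{-1}I)$. The covariance of each $\pi_t$ has eigenvalues between $R^{-O(1)}$ and $R^2$. For all $t$,
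\begin{equation}\label{eq:chi}
\int\pi_{t+1}^2/\pi_t\le e,\qquad\int\pi_t^2/\pi_{t+1}\le e.
\end{equation}
\end{lem}

The last measure locates a smaller sublevel set and also describes its shape. Let $R_1=200\beta d$. Call a pair $(\hat m,\hat A)\in\R^d\times\R^{d\times d}$ \emph{good} if
\begin{equation}\label{eq:good}
\hat m+\hat A\B\subseteq S(\tfrac18)\qquad\text{and}\qquad S(1)-S(1)\subseteq R_1\hat A\B.
\end{equation}

\begin{lem}[The end of the path]\label{lem:end}
Let $\hat m$ and $\hat\Sigma$ be the empirical mean and covariance of $R$ independent samples from $\pi_\tau$. Then $(\hat m,\frac18\hat\Sigma^{1/2})$ is good with probability at least $0.99$.
\end{lem}

\section{Optimization Algorithms}\label{sec:alg}

\subsection{Following the Path with Few Passes}

Given a set $\mathcal H$ of indices to be evaluated exactly, we estimate $h$ by
\begin{equation}\label{eq:est}
\hat h(x)=\ip gx+\sum_{i\in\mathcal H}b_i(x)+\frac n{n_0}\sum_{l=1}^{n_0}\mathbf 1\{i_l\notin\mathcal H\}\min\{b_{i_l}(x),q\}.
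\end{equation}
The indices $i_l$ are independent, uniform, and drawn afresh for each evaluation.

\titledbox{Screened Cooling Method}{Given $h$, integers $\lambda,J,s,n_0$, a radius $r$ and a precision $\xi$.
\begin{enumerate}
\item Query every summand at $0$, draw $\mathcal I$, and draw $R$ particles from $\mathcal N(0,\alpha_0^{-1}I)$.
\item For $t=0,\dots,\tau-1$, carry out the following phase.
\begin{enumerate}
\item For each of the first $J$ particles $x^j$, draw $y^j$ from $\nu_{\nabla k^*(x^j)}$ to precision $\xi$. Query every summand at each $y^j$, and set $\mathcal H=\{i:\max_jb_i(y^j)>q\}$.
\item Move each particle by $s$ steps of the ball walk of radius $r$ for $\pi_{t+1}$. Reject proposals outside $K'$. In the acceptance probability use \eqref{eq:est} for $h$, and compute $k^*$ to precision $\xi$.
\end{enumerate}
\item Return $(\hat m,\frac18\hat\Sigma^{1/2})$, computed from the particles.
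\end{enumerate}}

If an initial particle is outside $K'$, or the run is about to exceed the query bound below, the method returns $(0,I)$.

\begin{prop}[Guarantee for one run]\label{prop:run}
Under Assumptions A, the parameters can be chosen so that the output is good with probability at least $0.9$, the inequality $2R_1^4\le R$ holds, and the number of queries is $O(n\sqrt d\log^4(nd)+d^{\,C})$.
\end{prop}

\begin{proof}
Fix a subsample as in Lemma \ref{lem:sub}. All bounds $R^{O(1)}$ below hold uniformly over $L\le R$, which lets us choose $\lambda$ after the polynomial parameters. Take $\delta=R^{-O(1)}$ with $\delta\le1/(100\tau)$.

Suppose the particles enter phase $t$ with law $\pi_t^{\otimes R}$. We show that they leave within $\delta$ of $\pi_{t+1}^{\otimes R}$. To do so we couple them with exact ball walks from the same starting points. There are five sources of error, and we make each at most $\delta/5$.

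\emph{Mixing.} By Lemma \ref{lem:kin}, we can take $r=R^{-O(1)}$ so small that $|u|\le r$ implies $|u|_x<\frac18$ on $K'$. By Lemma \ref{lem:path} and (F4), after decreasing $r$ polynomially, $s=R^{O(1)}$ steps bring the exact walks jointly within $\delta/5$ of $\pi_{t+1}^{\otimes R}$.

\emph{Inexact test points.} If $R\xi\le\delta/5$, the $y^j$ can be coupled with independent exact test points for $\pi_t$, with failure probability at most $\delta/5$.

\emph{Missed summands.} Call $i$ \emph{quiet} if an exact test point $y$ has $b_i(y)\le q$ with probability at least $0.95$. This property depends only on $\pi_t$ and $K$. An index that is not quiet is left out of $\mathcal H$ with probability at most $0.95^J$. We choose $J=O(\log(nR))$ so that $n\,0.95^J\le\delta/5$.

\emph{Rare events.} Let $E$ be the set of $x\in K'$ such that $b_i(x+u)>q$ for some quiet $i$ and some $|u|\le r$. Proposition \ref{prop:amplify} gives $\pi_t(E)\le ne^{-\lambda}$. By \eqref{eq:chi} and Cauchy--Schwarz, $\pi_{t+1}(E)\le(e\,\pi_t(E))^{1/2}$. The density $\mu$ of an exact walk satisfies $\int\mu^2/\pi_{t+1}\le e$ at every step, since the walk preserves $\pi_{t+1}$. Hence
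\[
\mu(E)\le(e\,\pi_{t+1}(E))^{1/2}\le e\,(ne^{-\lambda})^{1/4}.
\]
With $\lambda=O(\log(nR))$, the probability that any of the $R(s+1)$ exact states lies in $E$ is at most $\delta/5$.

\emph{Inexact acceptance probabilities.} Outside the preceding events, every state and every proposal $x$ of the exact walks has $b_i(x)\le q$ for all $i\notin\mathcal H$. At such a point of $K'$ the estimate \eqref{eq:est} is unbiased. By Lemma \ref{lem:sub}(3), its variance is at most $nqM'/n_0=\sqrt nM'/n_0$. Take $n_0=\sqrt n\,(R/\xi)^{O(1)}$. By Chebyshev's inequality and Lemma \ref{lem:kin}, each estimate of $U_{t+1}$ is then within $2\xi$ of the truth, except with probability $2\xi$. The map $v\mapsto\min\{1,e^v\}$ is $1$-Lipschitz. So at each step the two walks can be coupled to disagree with probability at most $8\xi$. We take $\xi=\delta/(40Rs)$.

This proves the claim for one phase. Each phase is a Markov kernel on the particles, so the errors add. Including the initialization, the final particles are within $0.02$ of $\pi_\tau^{\otimes R}$. Lemmas \ref{lem:sub} and \ref{lem:end} now give success probability at least $0.96$.

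We have $L=O(\log^2(nR))$, $\beta=O(d\log^3(nR))$ and $R_1=O(d^2\log^3(nR))$. For large $C_0$ it follows that $L\le R$, $J\le R$ and $2R_1^4\le R$. Fix such a $C_0$.

Finally we count queries. The passes cost $n(1+J\tau)=O(n\sqrt d\log^4(nd))$. The test points lie in $K$, so $|\mathcal H|\le JM'\sqrt n$. All other operations therefore cost $\sqrt n\,R^{O(1)}=O(n^{2/3}d^{O(1)})=O(n+d^{\,C})$.
\end{proof}

\subsection{Restarting}

\titledbox{Assumptions B}{
\begin{itemize}
\item[B.1] Each $f_i:\R^d\to\R$ is convex.
\item[B.2] $\max_\B f-\min_\B f\le1$.
\end{itemize}}

Assumption B.2 only fixes the unit in which the error is measured. It places no bound on individual summands.

\begin{thm}[Upper bound for arbitrary convex sums]\label{thm:upper}
Let $\varepsilon,\delta\in(0,\frac14)$. Under Assumptions B, a randomized method returns $x\in\B$ with $f(x)-\min_\B f\le\varepsilon$ with probability at least $1-\delta$, using
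\[
O\Big(\big(n\sqrt d\,\log^4(nd)+d^{\,C}\big)\,\log\frac1\varepsilon\,\log\frac{\log(1/\varepsilon)}\delta\Big)
\]
queries.
\end{thm}

\begin{proof}
Let $F(x)=f(x)+2(|x|-1)_+$, and treat the penalty as one more summand. For $|x|>1$, convexity along the ray and B.2 give $F(x)\ge F(x/|x|)+|x|-1$. So it suffices to minimize $F$ on $\R^d$ and project onto $\B$.

Call $(z,A,\Delta)$ a \emph{frame} if $A$ is invertible and
\[
z+A\B\subseteq\{F\le\min F+\Delta\}\subseteq z+RA\B.
\]
Then $(0,I,1)$ is a frame. Given a frame, the function $h(y)=(F(z+Ay)-F(z))/\Delta$ satisfies Assumptions A, with $n+1$ summands. We work in these coordinates and construct a frame for $\Delta/4$.

Make $\ell$ independent runs of the screened cooling method. With probability at least $1-e^{-c\ell}$, more than half of the outputs are good. Assume that this happens.

Evaluate $h$ at each returned centre, at a cost of $\ell$ passes. Keep the centres whose value is within $\frac18$ of the smallest, and let $z'$ be their average. Every good centre is kept, and every kept centre lies in $S(\frac14)$.

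Say that two matrices are \emph{comparable} if the image of $\B$ under each is contained in $R_1$ times its image under the other. By \eqref{eq:good}, the matrices of any two good outputs are comparable. So we can select a returned matrix $A^\circ$ that is comparable with more than half of the outputs. It is then comparable with some good output. Hence $S(1)-S(1)\subseteq R_1^2A^\circ\B$, and $A^\circ\B\subseteq R_1^2\hat A\B$ for every good $\hat A$.

Put $A'=A^\circ/(2R_1^2)$. For $u\in A'\B$, the point $z'+u$ is the average of the kept centres after each good one is shifted by at most $2u$ in the direction of $u$. These shifted centres remain in $S(\frac18)$. Therefore
\[
z'+A'\B\subseteq S(\tfrac14)\subseteq z'+2R_1^4A'\B\subseteq z'+RA'\B,
\]
which gives the next frame. We run $\lceil\log_4(1/\varepsilon)\rceil$ stages with $\ell=O(\log(\log(1/\varepsilon)/\delta))$, and return the projection of the last centre.
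\end{proof}

\begin{remark}
The theorem covers convex programs with many constraints. Suppose we minimize $\phi_0$ on $\B$ subject to $\phi_1,\dots,\phi_n\le0$, where the program is feasible and all $\phi_i$ are convex with $|\phi_i|\le1$ on $\B$. Any $\varepsilon$-minimizer of $\phi_0+(3/\varepsilon)\sum_{i\ge1}(\phi_i)_+$ has objective value at most $\varepsilon$ above the optimum and violates no constraint by more than $\varepsilon$. Rescaling this sum only replaces $\log(1/\varepsilon)$ by $O(\log(n/\varepsilon))$. For $\varepsilon=1/\mathrm{poly}(nd)$, the leading term is thus $\tilde O(n\sqrt d)$, in place of the $O(nd)$ of \cite{clarkson}.
\end{remark}

\subsection{Summands with Power Growth}\label{sec:power}

The main examples in \cite{hd} grow like powers of the distance to the minimizer. When the summands have growth of this kind, the factor $\sqrt d$ disappears. Write $D_i(x,z)=f_i(x)-f_i(z)-\ip{\nabla f_i(z)}{x-z}$.

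\titledbox{Assumptions C}{
\begin{itemize}
\item[C.1] Each $f_i$ is differentiable, and for a known $\kappa\ge2$ we have $D_i(z+2u,z)\le\kappa D_i(z+u,z)$ for all $i,z,u$.
\end{itemize}}

Convex polynomials of degree at most $a$ satisfy C.1 with $\kappa=6^a$, by Chebyshev's bound on the growth of a polynomial outside an interval. The losses $|\ip wx-y|^a$ with $a>1$ satisfy it with $\kappa$ depending only on $a$. The exponents may differ between summands, and only $\kappa$ must be known.

\begin{prop}[Upper bound under power growth]\label{prop:power}
Under Assumptions B and C, Theorem \ref{thm:upper} holds with $n\sqrt d\log^4(nd)+d^{\,C}$ replaced by $n\log n+(d\log n)^{C\log\kappa}$.
\end{prop}

\begin{proof}
We modify a single run. The known penalty summand is evaluated exactly. Each other $b_i$ satisfies $b_i(2u)\le\kappa b_i(u)$, because C.1 is invariant under affine changes of variable.

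Draw $J=O(\log n)$ uniform points $y^j\in\B$, and put $s_i=\max_jb_i(y^j)$. Since $\sum_ib_i\le2$ on $\B$, we have $\sum_is_i\le2J$. With probability at least $1-n\,0.9^J\ge0.99$, every set $\{b_i\le s_i\}$ contains at least $0.9$ of the volume of $\B$. By Lemma \ref{lem:lc}(2), it then contains $\B/(4\sqrt{d+2})$. Repeated doubling gives $b_i\le R^{O(\log\kappa)}s_i$ on $R\B$.

Sampling $i$ in proportion to $s_i$ therefore gives an unbiased estimate of $\sum_ib_i(x)$ that is bounded by $R^{O(\log\kappa)}$ on all of $R\B$. Run the cooling method with $K_0=R\B$, omit step 2(a), and replace \eqref{eq:est} by the corresponding average of $R^{O(\log\kappa)}$ such estimates. The mixing and acceptance bounds in Proposition \ref{prop:run} still apply, and so does the restart argument.
\end{proof}

\section{Lower Bounds}\label{sec:lower}

An oracle is \emph{local} if its answer to $(i,x)$ depends only on $f_i$ in an arbitrarily small neighbourhood of $x$. It may return the whole subdifferential and all higher derivatives that exist. Queries are allowed anywhere in $\R^d$.

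\begin{thm}[Lower bound for arbitrary convex sums]\label{thm:lower}
Suppose $\log(nd)\le cd$ and $\varepsilon\le(nd)^{-C}$. Consider a randomized method that makes at most
\[
c\,n\sqrt d\,\frac{\log(1/\varepsilon)}{\log^{3/2}(nd)}
\]
queries to a local oracle. There are $\frac12$-Lipschitz convex functions $f_1,\dots,f_n$ on which its error in \eqref{eq:problem} exceeds $\varepsilon$ with probability at least $\frac12$.
\end{thm}

We describe the construction here and verify it in Appendix \ref{app:lower}. Its notation is independent of the previous sections. Put
\begin{gather*}
\theta=2\sqrt{\frac{\log(8nd)}d},\qquad N=\Big\lfloor\frac1{32\theta}\Big\rfloor,\qquad\Lambda=\frac{16N^2}\theta,\qquad G=2n\Lambda,\\
\eta=\frac\theta{32N^2\sqrt d},\qquad r=\frac\eta{8\sqrt N},\qquad\sigma=\frac{r\eta}{12G}.
\end{gather*}
For small $c$ we have $32\le N\le\sqrt d$.

\subsection{A Hidden Chain}

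Draw a uniformly random orthonormal family $v_1,\dots,v_N$, and independent uniform indices $i_1,\dots,i_N\in\{1,\dots,n\}$. Let
\[
a_j=\frac{N+1-j}N,\qquad t_j=\sum_{l\ge j}a_l,\qquad x^\circ=\sum_ja_jv_j.
\]
Let $z_\star$ be a nearest point of $\eta\mathbb Z^d$ to $x^\circ$. The \emph{links} of the chain are the affine functions
\[
\ell_1(x)=2-\ip{v_1}x,\qquad
\ell_j(x)=\ip{v_{j-1}-v_j}x-\frac1{2N}+\mathbf 1\{j=N\}\,N\ip{x^\circ-z_\star}x\quad(j\ge2).
\]
Since $t_j-t_{j+1}=a_j$ and $t_N=1/N$, they satisfy
\begin{equation}\label{eq:force}
\sum_jt_j\nabla\ell_j=-z_\star.
\end{equation}
We place link $j$ in summand $i_j$, behind a wall that is common to all summands:
\begin{align*}
W(x)&=\max\big\{\ip px+\sqrt{1-|p|^2}:\ |p|\le1,\ |\ip p{v_j}|\le\theta\text{ for all }j\big\},\\
H_i(x)&=\max\Big\{\Lambda(W(x)-2),\ \sum_{j:\,i_j=i}t_j\,\ell_j(x)_+\Big\}.
\end{align*}
These functions are convex. The wall forces a method to find the links in order, and each link takes a search through the summands. Let $\mathcal U=z_\star+\frac1{4N}\B$.

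\begin{lem}[Cost of one chain]\label{lem:chain}
Consider any method with a local oracle for $H_1,\dots,H_n$. With probability at least $\frac12$, none of its first $\lfloor nN/16\rfloor$ query points lies in $\mathcal U$.
\end{lem}

\subsection{Repeating the Chain at Every Scale}

We cannot simply put a smaller copy of the problem near $z_\star$, because its wall would reveal $z_\star$. Instead we put an independent copy near every point of $\mathcal Z=\eta\mathbb Z^d\cap2\sqrt N\,\B$.

An instance of depth $0$ has $F_i=0$ for all $i$. An instance of depth $m$ consists of a chain as above and independent instances $(F_i^z)_i$ of depth $m-1$, one for each $z\in\mathcal Z$. Its summands are
\begin{equation}\label{eq:recursion}
F_i(x)=nH_i(x)+\max_{z\in\mathcal Z}Q_{i,z}(x),\qquad
Q_{i,z}(x)=\ip zx-\frac{|z|^2}2+\sigma F_i^z\Big(\frac{x-z}r\Big).
\end{equation}
Write $F$ and $F^z$ for the averages over $i$. By \eqref{eq:force}, the chain cancels the slope of the tile at $z_\star$, so this tile determines the minimizer.

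\begin{lem}[Structure of the recursion]\label{lem:rec}
Each $F_i$ is convex and $G$-Lipschitz with $|F_i(0)|\le G$, and $F$ has a global minimizer in $2\sqrt N\,\B$. For depth $m\ge1$, the restriction of $F_i$ to the complement of $\mathcal U$ does not depend on the instance at $z_\star$, and
\begin{equation}\label{eq:gap}
F(x)-\min F\ \ge\ \sigma\Big(F^{z_\star}\Big(\frac{x-z_\star}r\Big)-\min F^{z_\star}\Big)+\frac{\mathbf 1\{x\notin\mathcal U\}}{128N^2}.
\end{equation}
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Draw an instance of depth $m$, and call it level $1$. Let level $s+1$ be the instance at the point $z_\star$ of level $s$. Let $\mathcal U_s$ be the set $\mathcal U$ of level $s$, expressed in the original coordinates. Since $\mathcal U\subseteq2\sqrt N\,\B$ and $2\sqrt Nr=\eta/4$, these sets are nested.

Fix the random bits of the method. Count its output as one more query, and repeat that query indefinitely. Let $T_s$ be the index of the first query in $\mathcal U_s$, and put $T_0=1$.

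Condition on all the data outside the level-$s$ instance. By Lemma \ref{lem:rec}, this determines $T_1,\dots,T_{s-1}$ and the queries up to time $T_{s-1}$. Condition also on all the instances $(F_i^z)_i$ from which level $s$ is built. The chain of level $s$ still has its original distribution. Every later query can be answered with one local query to the functions $H_i$ of this chain. By Lemma \ref{lem:chain},
\[
T_s\ge T_{s-1}+\lfloor nN/16\rfloor
\]
with conditional probability at least $\frac12$. The number of levels at which this inequality holds therefore dominates a $\mathrm{Binomial}(m,\frac12)$ variable. So $T_m\ge1+mnN/64$ with probability at least $\frac12$.

On this event, a method with fewer than $mnN/64$ queries returns a point outside $\mathcal U_m$. Iterating \eqref{eq:gap} shows that its error is at least $\sigma^{m-1}/(128N^2)$.

Now set $f_i(x)=F_i(2\sqrt Nx)/(4\sqrt NG)$. These functions are $\frac12$-Lipschitz, and their average has a global minimizer in $\B$. The rescaled error is at least $(nd)^{-C'm}$ for an absolute constant $C'$. Take $m=\lfloor\log(1/\varepsilon)/(2C'\log(nd))\rfloor$, which is positive for large $C$, and recall that $N=\Omega(\sqrt{d/\log(nd)})$. Averaging over the random bits and the instance gives a fixed instance on which the method fails with probability at least $\frac12$.
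\end{proof}

\section{Conclusion}

For a large convex sum about which nothing else is known, a digit of accuracy costs $\sqrt d$ passes, up to logarithmic factors. This is the square root of the cost with full gradients. The geometric information that makes it possible can be learned from a subsample and stored in a kinetic energy. Under power growth, logarithmically many passes per digit are enough.

The result concerns oracle complexity, and the method is not practical. We have not optimized the exponent $C$, which is large because the samplers are nested. For $n<d^{\,C}$ the complexity remains open. It lies between $(d+n\sqrt d)\log(1/\varepsilon)$ and $nd\log(1/\varepsilon)$, up to logarithmic factors. It would also be interesting to know whether a stochastic momentum method driven by the same kinetic energy can attain the optimal rate.

\begin{thebibliography}{99}
\bibitem{katyusha} Z.~Allen-Zhu. Katyusha: The first direct acceleration of stochastic gradient methods. \emph{Journal of Machine Learning Research}, 18, 2018.
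\bibitem{ball} K.~Ball. An elementary introduction to modern convex geometry. In \emph{Flavors of Geometry}, 1997.
\bibitem{bdh} R.~Bardenet, A.~Doucet, and C.~Holmes. On Markov chain Monte Carlo methods for tall data. \emph{Journal of Machine Learning Research}, 18, 2017.
\bibitem{bl} H.~J. Brascamp and E.~H. Lieb. On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation. \emph{Journal of Functional Analysis}, 22, 1976.
\bibitem{be} S.~Bubeck and R.~Eldan. The entropic barrier: a simple and optimal universal self-concordant barrier. In \emph{COLT}, 2015.
\bibitem{wall} S.~Bubeck, Q.~Jiang, Y.~T. Lee, Y.~Li, and A.~Sidford. Complexity of highly parallel non-smooth convex optimization. In \emph{NeurIPS}, 2019.
\bibitem{chewi} S.~Chewi. The entropic barrier is $n$-self-concordant. In \emph{Geometric Aspects of Functional Analysis}, 2023.
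\bibitem{clarkson} K.~L. Clarkson. Las Vegas algorithms for linear and integer programming when the dimension is small. \emph{Journal of the ACM}, 42, 1995.
\bibitem{cv} B.~Cousins and S.~Vempala. Gaussian cooling and $O^*(n^3)$ algorithms for volume and Gaussian volume. \emph{SIAM Journal on Computing}, 47, 2018.
\bibitem{dong} S.~Dong, H.~Jiang, Y.~T. Lee, S.~Padmanabhan, and G.~Ye. Decomposable non-smooth convex optimization with nearly-linear gradient oracle complexity. In \emph{NeurIPS}, 2022.
\bibitem{llt} S.~Gopi, Y.~T. Lee, D.~Liu, R.~Shen, and K.~Tian. Algorithmic aspects of the log-Laplace transform and a non-Euclidean proximal sampler. In \emph{COLT}, 2023.
\bibitem{gm} M.~Gromov and V.~D. Milman. A topological application of the isoperimetric inequality. \emph{American Journal of Mathematics}, 105, 1983.
\bibitem{norms} A.~Jambulapati, J.~R. Lee, Y.~P. Liu, and A.~Sidford. Sparsifying sums of norms. In \emph{FOCS}, 2023.
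\bibitem{glm} A.~Jambulapati, J.~R. Lee, Y.~P. Liu, and A.~Sidford. Sparsifying generalized linear models. In \emph{STOC}, 2024.
\bibitem{jlsw} H.~Jiang, Y.~T. Lee, Z.~Song, and S.~C. Wong. An improved cutting plane method for convex optimization, convex-concave games, and its applications. In \emph{STOC}, 2020.
\bibitem{svrg} R.~Johnson and T.~Zhang. Accelerating stochastic gradient descent using predictive variance reduction. In \emph{NIPS}, 2013.
\bibitem{kv} A.~T. Kalai and S.~Vempala. Simulated annealing for convex optimization. \emph{Mathematics of Operations Research}, 31, 2006.
\bibitem{ls} Y.~T. Lee and A.~Sidford. Path finding methods for linear programming. In \emph{FOCS}, 2014.
\bibitem{lv06} L.~Lov\'asz and S.~Vempala. Fast algorithms for logconcave functions: sampling, rounding, integration and optimization. In \emph{FOCS}, 2006.
\bibitem{lv07} L.~Lov\'asz and S.~Vempala. The geometry of logconcave functions and sampling algorithms. \emph{Random Structures \& Algorithms}, 30, 2007.
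\bibitem{dual} C.~J. Maddison, D.~Paulin, Y.~W. Teh, and A.~Doucet. Dual space preconditioning for gradient descent. \emph{SIAM Journal on Optimization}, 31, 2021.
\bibitem{hd} C.~J. Maddison, D.~Paulin, Y.~W. Teh, B.~O'Donoghue, and A.~Doucet. Hamiltonian descent methods. arXiv:1809.05042, 2018.
\bibitem{ny} A.~S. Nemirovsky and D.~B. Yudin. \emph{Problem Complexity and Method Efficiency in Optimization}. Wiley, 1983.
\bibitem{nesterov} Y.~Nesterov. \emph{Introductory Lectures on Convex Optimization}. Kluwer, 2004.
\bibitem{vaidya} P.~M. Vaidya. A new algorithm for minimizing convex functions over convex sets. \emph{Mathematical Programming}, 73, 1996.
\bibitem{ws} B.~Woodworth and N.~Srebro. Tight complexity bounds for optimizing composite objectives. In \emph{NIPS}, 2016.
\end{thebibliography}

\appendix

\section{Proofs for the Gibbs measures}\label{app:gibbs}

\begin{proof}[Proof of Lemma \ref{lem:lc}]
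For $v$ in the support and $s\in(0,\frac12]$, let $T(x)=(1-s)x+sv$. Convexity gives $U(T(x))\le U(x)-s(U(x)-U(v))$.

\emph{Part 1.} Take $v$ to be a minimizer of $U$. Integrating $\pi$ over the image of $T$ gives $1\ge(1-s)^d\,\E_\pi e^{s(U-\min U)}$. Apply Jensen's inequality and let $s\to0$.

\emph{Part 2.} Let $Z$ be a real log-concave variable with mean $0$ and variance $1$. It satisfies $\Prob(Z\ge0)\ge1/e$ and has density at most $1$ \cite[Section 5]{lv07}. So $\Prob(Z\ge\frac14)>0.1$. Suppose a point of $m+\frac14\Sigma^{1/2}\B$ lies outside the given set. Then some half-space contains this point and is disjoint from the set. That half-space has measure greater than $0.1$, a contradiction.

\emph{Part 3.} Take $s=1/(2(d+t))$. The image of $\pi$ under $T$ has density at most $(1-s)^{-d}e^{st}\pi\le e\pi$, and its mean is $m+s(v-m)$. Cauchy--Schwarz gives $s|\Sigma^{-1/2}(v-m)|\le\sqrt e\le2$.
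\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:sub}]
By Markov's inequality, part 1 fails with probability at most $1/200$.

For part 2, consider $x_\star$, the $w_j$, and the $2d$ signed coordinate vectors. These are at most $4d$ points of $S(1)$. At each of them, the sampled sum in \eqref{eq:bodies} has expectation at most $2R$. So they all lie in $K_0$, except with probability $8dR/M=1/250$. The convex hull of the signed coordinate vectors contains $d^{-1/2}\B$.

For part 3, write $\psi(y)=\sum_i\min\{b_i(y),q\}$. The sampled sum at $y$ is at least $\sum_{i\in\mathcal I}\min\{b_i(y)/q,1\}$. This is a sum of independent variables in $[0,1]$, and its mean is $\psi(y)$. If $\psi(y)>2M$, the Chernoff bound gives $\Prob(y\in K_0)\le e^{-M/4}$. The grid $(100d)^{-1}\mathbb Z^d$ has at most $(200dR+1)^d$ points in $R\B$. So, except with probability $1/1000$, every grid point in $K_0$ has $\psi\le2M$.

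Now let $y\in K$. By part 2, $y+\B/(100\sqrt d)\subseteq K_0$, so $K_0$ contains a grid cell around $y$. By Carath\'eodory's theorem, $y$ is a convex combination of $d+1$ vertices of this cell. Each $b_i(y)$ is at most the largest value of $b_i$ at these vertices. Hence $\psi(y)\le2M(d+1)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:kin}]
Since $k(0)=0$, we have $k^*\ge0$. Put $\rho=1/(200\sqrt d)$, so that $x+\rho\B\subseteq K$. For $|x'-x|\le\rho/2$, restrict the integral in \eqref{eq:kinetic} to $x'+\frac\rho2\B$ and apply Jensen's inequality. This gives $k(p)\ge\ip p{x'}-d\log(2R/\rho)$ for all $p$, that is, $k^*(x')\le I_0$.

By convexity, $p=\nabla k^*(x)$ therefore satisfies $|p|\le2I_0/\rho$. Apply Lemma \ref{lem:lc}(3) to $\nu_p$, whose mean is $x$ and whose potential varies by at most $2R|p|$. For a unit vector $u$ we get $|\rho u|_x\le4(d+2R|p|)$, which is the norm bound.

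To compute $k^*(x)$, we maximize the concave function $p'\mapsto\ip{p'}x-k(p')$ over the ball of radius $2I_0/\rho$. Its gradient is $x-\E_{\nu_{p'}}y$, which has norm at most $2R$. By (F3) and averaging, this gradient can be estimated to any inverse polynomial accuracy and confidence with polynomially many membership tests. Projected gradient ascent with averaging then finds, with probability $1-\xi/4$, a point $\hat p$ that is suboptimal by at most $\xi^2/8$. It uses $(R/\xi)^{O(1)}$ tests.

Evaluating $k(\hat p)$ by (F3) gives the estimate of $k^*(x)$. The suboptimality of $\hat p$ equals $\mathrm{KL}(\nu_p\,\|\,\nu_{\hat p})$. By Pinsker's inequality $\nu_{\hat p}$ is within $\xi/4$ of $\nu_p$, and (F3) gives the sample. Each membership test costs at most $200\sqrt n$ queries.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:path}]
Write $V=\beta h+Lk^*$. On $K'$ we have $V\ge-\beta$. The ball $\B/(2\sqrt d)$ lies in $K'$, and $V\le2\beta$ on it.

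\emph{The initial measure.} Put $\Gamma=6\beta\sqrt d$. By convexity, $V(x)-V(0)\ge-\Gamma|x|$ on $K'$, and $V(x)-V(0)\le\Gamma|x|$ on the small ball. The density of $\pi_0$ relative to $\mathcal N(0,\alpha_0^{-1}I)$ is proportional to $w=e^{V(0)-V}\mathbf 1_{K'}$, and
\[
|w(x)-1|\le e^{\Gamma|x|}-1+\mathbf 1\{|x|>1/(2\sqrt d)\}.
\]
When $\alpha_0\ge\Gamma^2d$, the right side has Gaussian mean $O(\Gamma\sqrt{d/\alpha_0})$. So a suitable $\alpha_0=R^{O(1)}$ gives the stated distance.

\emph{The covariance.} The upper bound follows from $K'\subseteq R\B$. For $|v|=1/(2\sqrt d)$ we have $U_t(\pm v)-\min U_t\le3\beta+\alpha_0$. Apply Lemma \ref{lem:lc}(3) to $v$ and $-v$ and subtract. This gives $|\Sigma^{-1/2}v|\le R^{O(1)}$, which is the lower bound.

\emph{Consecutive measures.} Let $\Psi(\alpha)=\log\int_{K'}e^{-V-\alpha|x|^2/2}$ for $\alpha>0$, and take expectations under the corresponding density. Lemma \ref{lem:lc}(1) gives
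\[
\tfrac\alpha2\,\E|x|^2\le V(0)+d-\min V\le LI_0+d+\beta\le2\beta.
\]
By (F1) with $\Phi=\alpha|x|^2/2$,
\[
\Psi''(\alpha)=\Var\big(\tfrac12|x|^2\big)\le\E|x|^2/\alpha\le4\beta/\alpha^2.
\]
The logarithms of the two integrals in \eqref{eq:chi} are second differences of $\Psi$ with increment $\alpha_t/(4\sqrt\beta)$, centred at $\alpha_{t+1}$ and $\alpha_t$ respectively. All the arguments involved are at least $\alpha_t/2$. Each second difference is therefore at most $\frac{\alpha_t^2}{16\beta}\cdot\frac{16\beta}{\alpha_t^2}=1$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:end}]
Let $m$ and $\Sigma$ be the mean and covariance of $\pi_\tau$. Put $\gamma=0.99^2$, so that $K'=\gamma K_0$. On $K'$,
\[
\beta h\le U_\tau\le\beta h+LI_0+\tfrac12.
\]
The point $\gamma x_\star$ lies in $K'$, and $h(\gamma x_\star)\le\gamma h(x_\star)\le h(x_\star)+0.02$. So on the set $\{U_\tau\le\min U_\tau+10d\}$ we have
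\[
h\le h(x_\star)+0.02+(LI_0+\tfrac12+10d)/\beta\le h(x_\star)+\tfrac18.
\]
This set has measure at least $0.9$, by Lemma \ref{lem:lc}(1) and Markov's inequality. Lemma \ref{lem:lc}(2) gives $m+\frac14\Sigma^{1/2}\B\subseteq S(\frac18)$.

Each $\gamma w_j$ lies in $K'\cap S(1)$. By Lemma \ref{lem:lc}(3),
\[
|\Sigma^{-1/2}(\gamma w_j-m)|\le4(d+\beta+LI_0+\tfrac12)\le5\beta.
\]
Because the simplex has largest volume, every point of $S(1)$ is an affine combination of the $w_j$ with coefficients in $[-1,1]$. It follows that
\[
S(1)-S(1)\subseteq10\gamma^{-1}\beta(d+1)\,\Sigma^{1/2}\B\subseteq16\beta d\,\Sigma^{1/2}\B.
\]

An isotropic log-concave vector $X$ satisfies $\E|X|^4=O(d^2)$ \cite[Section 5]{lv07}. For large $C_0$, Chebyshev's inequality therefore gives $|\Sigma^{-1/2}(\hat m-m)|\le\frac1{16}$ and $\frac12\Sigma\preceq\hat\Sigma\preceq2\Sigma$ with probability at least $0.99$. Both inclusions in \eqref{eq:good} follow, since $\frac1{16}+\frac{\sqrt2}8\le\frac14$ and $16\cdot8\sqrt2\le200$.
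\end{proof}

\section{Proofs for the lower bound}\label{app:lower}

The function $W$ is $1$-Lipschitz. Taking $p=0$ and $p=\theta x/|x|$ in its definition gives $W(x)\ge\max\{1,\theta|x|\}$. Also $W(x^\circ)\le1+N\theta\le1+\frac1{32}$. Since $|x^\circ-z_\star|\le\eta\sqrt d/2$, the correction in the last link satisfies
\begin{equation}\label{eq:corr}
N|\ip{x^\circ-z_\star}x|\le\frac1{16N}\qquad\text{whenever }W(x)\le4.
\end{equation}

\begin{proof}[Proof of Lemma \ref{lem:chain}]
For $1\le j\le N$, let $P_j$ be the projection onto the orthogonal complement of $v_1,\dots,v_{j-1}$, and put $\rho_j(x)=\sqrt{1+|P_jx|^2}$. Call $x$ \emph{$j$-generic} if
\[
|\ip{v_l}x|<\theta\rho_j(x)\qquad\text{for all }l\ge j.
\]
This is an open condition. Define $W_j$ like $W$, keeping only the constraints that involve $v_1,\dots,v_{j-1}$, and put
\[
H_{i,j}(x)=\max\Big\{\Lambda(W_j(x)-2),\ \sum_{l\le j:\,i_l=i}t_l\,\ell_l(x)_+\Big\}.
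\]

\emph{Generic points.} We claim that a $j$-generic point $x$ satisfies $H_i(x)=H_{i,j}(x)$ and $x\notin\mathcal U$. In the definition of $W_j(x)$, fix the part of $p$ in the span of $v_1,\dots,v_{j-1}$ and maximize over the rest. This shows that a maximizer has $P_jp=aP_jx/\rho_j(x)$ for some $a\in[0,1]$. By genericity it satisfies the omitted constraints. Hence $W(x)=W_j(x)\ge\rho_j(x)$.

If $W(x)\ge4$, the wall dominates all the links together, because
\[
\sum_lt_l\,\ell_l(x)_+\le N^2(2+2|x|)\le4N^2W(x)/\theta\le\Lambda(W(x)-2).
\]
If $W(x)<4$, then \eqref{eq:corr} gives $\ell_l(x)\le8\theta+\frac1{16N}-\frac1{2N}<0$ for every $l>j$. In both cases $H_i(x)=H_{i,j}(x)$.

If $x$ were in $\mathcal U$, we would have $W(x)\le2$, and genericity would give $|\ip{v_N}x|<2\theta\le\frac1{16N}$. But $\ip{v_N}{x^\circ}=1/N$ and $|x-x^\circ|\le\frac1{2N}$. This contradiction proves the claim.

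\emph{A simulated oracle.} Keep a counter $j$, initially $1$, and answer the query $(i,x)$ using $H_{i,j}$. If $i=i_j$, reveal $v_j$ and increase the counter. Stop when it reaches $N+1$. While the counter equals $j$, the history contains no information about $v_j,\dots,v_N$ beyond their orthogonality to the earlier vectors. Each of them is therefore uniform on the unit sphere of a subspace of dimension at least $d/2$.

By the standard bound for spherical caps \cite[Lemma 2.2]{ball}, a query fails to be $j$-generic with probability at most $2Ne^{-d\theta^2/4}=N/(4nd)$. The probability that this happens among the first $\lfloor nN/16\rfloor$ queries is less than $\frac14$.

When the counter first reaches $j$, the index $i_j$ is uniform and independent of the history. The answers do not depend on it until it is queried. So it is found within $n/8$ queries with probability at most $\frac18$. By Markov's inequality, with probability at least $\frac34$ more than half of the links take more than $n/8$ queries each. In that case the simulation lasts more than $nN/16$ queries.

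With probability at least $\frac12$, then, the first $\lfloor nN/16\rfloor$ queries all occur before the simulation stops, and each is generic for the current counter. By the claim they avoid $\mathcal U$. Since genericity is open, the true local oracle gives the same answers to them.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:rec}]
We use induction on the depth, the case of depth $0$ being clear. Convexity is immediate from \eqref{eq:recursion}. The induction hypothesis gives
\begin{equation}\label{eq:tile}
\Big|Q_{i,z}(x)-\frac{|x|^2}2+\frac{|x-z|^2}2\Big|\le\frac\eta{12}\big(r+|x-z|\big).
\end{equation}
The function $H_i$ is $\Lambda$-Lipschitz, and $0\le H_i(0)\le2N$. So $F_i$ has Lipschitz constant at most $n\Lambda+2\sqrt N+\eta/12\le G$, and $|F_i(0)|\le2nN+1\le G$.

By \eqref{eq:force}, the sum $\sum_iH_i(x)$ is at least $\sum_jt_j\ell_j(x)$, which is a constant minus $\ip{z_\star}x$. Keeping only the tile $z_\star$ in \eqref{eq:recursion}, we obtain a constant $\zeta$ such that
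\begin{equation}\label{eq:minorant}
F(x)\ge\zeta+\sigma F^{z_\star}\big((x-z_\star)/r\big)\qquad\text{for all }x.
\end{equation}

\emph{Points near $z_\star$.} Suppose $|x-z_\star|\le\eta/4$. Then $|x-x^\circ|\le\frac1{16N}$, so $W(x)<2$. We have $\ell_1(x)>0$, and \eqref{eq:corr} gives $\ell_j(x)\ge\frac1{2N}-\frac3{16N}>0$ for $j\ge2$. Hence $\sum_iH_i(x)=\sum_jt_j\ell_j(x)$.

For any other $z\in\mathcal Z$, the distance $D=|x-z|$ is at least $3\eta/4$, and $|x-z_\star|\le D/3$. By \eqref{eq:tile},
\[
Q_{i,z_\star}(x)-Q_{i,z}(x)\ge\tfrac49D^2-\tfrac13\eta D\ge0.
\]
So equality holds in \eqref{eq:minorant} on the ball $z_\star+\frac\eta4\B=z_\star+2\sqrt Nr\,\B$. By induction, this ball contains a minimizer of the right side. Therefore $\min F=\zeta+\sigma\min F^{z_\star}$. The minimum is attained in $2\sqrt N\,\B$, since $|x^\circ|\le\sqrt N$.

\emph{Points outside $\mathcal U$.} Suppose $D=|x-z_\star|>\frac1{4N}$. Move a distance $\frac1{4N}$ from $z_\star$ towards $x$, and round to the lattice. This gives $z\in\mathcal Z$ with $|x-z|\le D-\frac1{8N}$. By \eqref{eq:tile}, for every $i$,
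\[
Q_{i,z}(x)-Q_{i,z_\star}(x)\ge\frac D{16N}-\frac{\eta D}3\ge\frac D{32N}\ge\frac1{128N^2}.
\]
This holds whatever the instance at $z_\star$ is, so that instance does not affect $F_i$ outside $\mathcal U$. It also improves \eqref{eq:minorant} by $1/(128N^2)$ there, which proves \eqref{eq:gap}.
\end{proof}

\end{document}
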